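\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\En}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sV}{\mathsf V}
\newcommand{\sP}{\mathsf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Expect}{\mathbb E}
\DeclareMathOperator{\Div}{div}
\newcommand{\proofstep}[1]{\par\medskip\noindent\emph{#1.}\ }

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{assu*}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Size of chaos for Coulomb plasmas:\\
the Landau correction to the mean field limit}
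\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the size of chaos for $N$ Langevin particles on the
three-dimensional torus that repel each other through the Coulomb force, in
the mean field scaling and without cutoff. On every time interval on which
the Vlasov--Poisson--Fokker--Planck solution is regular, each fixed marginal
differs from its limit by $(\log N)/N$ times an explicit profile, up to a
smaller error in total variation. The profile solves the linearized equation
with the Landau collision operator as its source. This derives Landau's
operator, with its Coulomb logarithm and its constant, from the dynamics of
point charges. For prepared initial data we also compute the local relative
entropy to leading order. It is of order $(\log N)^2/N^2$, so the $N^{-2}$ law
of regular interactions fails for plasmas. The main tool is an interaction
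Morawetz inequality for the BBGKY hierarchy.
\end{abstract}

\section{Introduction}

Let $\T^3=(\R/\mathbb Z)^3$ and let $\X=\T^3\times\R^3$ be the phase space,
with points $z=(x,v)$. We identify $x\in\T^3$ with its representative in
$[-1/2,1/2)^3$. Let $W$ be the \emph{Coulomb potential}, that is,
$-\Delta W=\delta_0-1$, with the additive constant chosen so that
$W\geqslant0$. The force is
\[
K(x)=-\nabla W(x)=\frac{x}{4\pi|x|^3}+O(1).
\]
Fix $\sigma>0$. We study the particles $Z^i=(X^i,V^i)$,
$i\in[N]=\{1,\dots,N\}$, that solve
\begin{equation}\label{eq:sde}
\dd X^i_t=V^i_t\dd t,\qquad
\dd V^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t)\dd t-\sigma V^i_t\dd t
+\sqrt{2\sigma}\dd B^i_t,
\end{equation}
where the $B^i$ are independent Brownian motions. The total energy is a
Lyapunov function, so the solution is global and the particles never meet.
The mean field Coulomb Gibbs measure is invariant. The limit of
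\eqref{eq:sde} as $N\to\infty$ is the \emph{Vlasov--Poisson--Fokker--Planck
equation}
\begin{equation}\label{eq:vpfp}
\partial_tm+v\cdot\nabla_xm+\sE[m]\cdot\nabla_vm=\sigma\Div_v(\nabla_vm+vm),
\qquad \sE[m](x)=\int_\X K(x-x_*)m(z_*)\dd z_*.
\end{equation}
Write $m^{N,k}_t$ for the law of $(Z^1_t,\dots,Z^k_t)$. The \emph{size of
chaos} \cite{PPS,Duerinckx} is the distance from $m^{N,k}_t$ to
$m_t^{\otimes k}$, measured in total variation or by the relative entropy
$H(\mu|\nu)=\int\log(\dd\mu/\dd\nu)\dd\mu$.

For regular interactions this distance is well understood. Lacker
\cite{LackerGibbs,LackerHier} showed that the entropy is $O(k^2/N^2)$, which
gives $O(k/N)$ in total variation. The bound was made uniform in time by
Lacker and Le Flem \cite{LLF}, refined to all orders by Hess-Childs and Rowan
\cite{HCR}, and extended to some singular first-order systems by S.~Wang
\cite{SWang}. Ren and Wang \cite{RenWang} removed the smallness condition for
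Gibbs measures. Their paper, which concerns overdamped diffusions, ends with
the problem of sharp chaos for dynamics with singular forces. We address that
problem for the three-dimensional plasma \eqref{eq:sde}.

For this system even the mean field limit is recent. Bresch, Jabin and Soler
\cite{BJS} introduced energy-weighted $L^q$ estimates for the BBGKY hierarchy
and treated the two-dimensional Coulomb force. In three dimensions, Feng and
Z.~Wang \cite{FengWang} proved convergence for short times. Jiang and Wu
\cite{JiangWu1} obtained the rate $N^{-b}$ in total variation for every
$b<1/3$, again for short times, and then proved quantitative convergence on
arbitrary finite intervals \cite{JiangWu2}. The sharp rate $1/N$ and the first
correction to the mean field limit are known for smooth forces
\cite{Duerinckx}, for bounded forces \cite{HCR,DJ}, and, for short times, for
square-integrable forces, by the work of Duerinckx and Jabin \cite{DJ}. The
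Coulomb force does not even belong to $L^{3/2}$, and the formula for the $1/N$
correction diverges for it.

Landau \cite{Landau} predicted what should happen instead. An encounter at
distance $r$ changes a velocity by about $1/(Nr)$, and a particle has such
encounters at the rate $Nr\dd r$. The resulting diffusion coefficient is
$N^{-1}\int\dd r/r$. Every scale between $1/N$ and $1$ contributes equally,
and the total is the \emph{Coulomb logarithm} $(\log N)/N$. The predicted
correction to \eqref{eq:vpfp} is $\frac{\log N}{N}Q(m)$, where
\begin{equation}\label{eq:landau}
Q(m)=\frac1{8\pi}\Div_v\int_{\R^3}\frac{\Pi(v-v_*)}{|v-v_*|}
\bigl(m(x,v_*)\nabla_vm(x,v)-m(x,v)\nabla_vm(x,v_*)\bigr)\dd v_*
\end{equation}
and $\Pi(v)$ is the orthogonal projection onto $v^\perp$. The rigorous results
that we know in this direction concern regular potentials
\cite{BPS,Duerinckx,DSR}, a truncated hierarchy \cite{VW}, or a tagged
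particle in a free gas \cite{BLB}. We prove Landau's prediction for the full
system \eqref{eq:sde}, far from equilibrium and in a strong norm. In
particular the optimal rate of propagation of chaos is $(\log N)/N$.

The proof has three parts. First, the term of the hierarchy that couples $k$
particles to a further one is unbounded on $L^2$. Repulsion, however, limits
the time that two particles can spend close together. We express this by an
\emph{interaction Morawetz inequality} for the exact $k$-particle dynamics,
with constants independent of $N$. After integration in time, it bounds the
coupling on $L^p$ for every $p>2$, and on $L^2$ up to a factor
$(\log N\log\log N)^{1/2}$. The multiplier is of a classical type: see
\cite{Morawetz}, its kinetic form in \cite{LP} and its interaction form in
\cite{CKSTT}.

Second, we show that correlations of three or more particles are
$O(N^{-11/10})$. We use the linear correlations of \cite{PPS,DJ}, taken here
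relative to the Gibbs weights. They are first shown to be very small in a weak
norm when their order is large. The gain at small scales in the Morawetz
inequality, together with hypoelliptic smoothing, turns this into a strong
bound, which we then carry down the hierarchy.

Third, we solve the remaining two-particle equation explicitly on all but
$O(\log\log N)$ dyadic scales. The explicit solution produces
\eqref{eq:landau}. The Morawetz inequality shows that the other scales, which
include the large-angle collisions, contribute $o(\log N)/N$.

\bigskip

Section~\ref{sec:main} states the results, and the later sections prove them
in the same order.

\section{Main results}\label{sec:main}

Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and fix any $T<\infty$.

\begin{assu*}
The probability densities $m_t=n(t,\cdot)M$ form a smooth solution of
\eqref{eq:vpfp} on $[0,T]$. The function $n$ and all its derivatives in $z$
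are bounded on $[0,T]\times\X$, and $\inf n>0$.
\end{assu*}

We consider two initial laws. One is $m_0^{\otimes N}$. The other, called the
\emph{prepared law}, is $m_0^{\otimes N}$ conditioned on
\[
\Omega=\Bigl\{\min_{i\ne j}|x_i-x_j|\geqslant\frac1N,\quad
\max_i\frac1N\sum_{j\ne i}W(x_i-x_j)\leqslant C_0\Bigr\},
\]
where $C_0$ is a large enough constant depending on $m_0$. This conditioning
is the one used by Jiang and Wu \cite{JiangWu1}. It removes an event of
probability $O(1/N)$.

The \emph{Landau corrector} $c$ is the solution, with $c_t\in L^2(M^{-1})$, of
the linear equation
\begin{equation}\label{eq:corrector}
\partial_tc+v\cdot\nabla_xc+\sE[m]\cdot\nabla_vc+\sE[c]\cdot\nabla_vm
=\sigma\Div_v(\nabla_vc+vc)+Q(m),\qquad c_0=0.
\end{equation}
It exists and is unique by the $L^2$ energy estimate for its equivalent form
\eqref{eq:g} below.

\begin{thm}\label{thm:main}
Let the initial law be $m_0^{\otimes N}$ or the prepared law. For every
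$k\geqslant1$ there is a constant $C$ such that, for all large $N$ and all
$t\in[0,T]$,
\[
\biggl\|m^{N,k}_t-m_t^{\otimes k}-\frac{\log N}{N}\sum_{i\in[k]}
m_t^{\otimes(i-1)}\otimes c_t\otimes m_t^{\otimes(k-i)}\biggr\|_{L^1}
\leqslant C\,\frac{(\log N)^{1/2}(\log\log N)^{3/2}}{N}.
\]
Moreover,
$\|m^{N,k}_t-(m^{N,1}_t)^{\otimes k}\|_{L^1}\leqslant C(\log\log N)/N$.
\end{thm}

\begin{thm}\label{thm:entropy}
For the prepared law, every $k\geqslant1$ and every $t\in[0,T]$,
\[
\lim_{N\to\infty}\Bigl(\frac{N}{\log N}\Bigr)^{2}
H(m^{N,k}_t|m_t^{\otimes k})=\frac k2\int_\X\frac{c_t^2}{m_t}.
\]
\end{thm}

\begin{rem}
As $t\to0$, we have $c_t/t\to Q(m_0)$ in distributions. By Landau's
$H$-theorem, $Q(m_0)=0$ only if $m_0$ is a local Maxwellian. For all other
data, $c_t\ne0$ for small $t>0$, so the orders $(\log N)/N$ and
$(\log N)^2/N^2$ are exact. The leading term of the entropy is linear in $k$
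because it comes from a shift of the one-particle law. The dependence between
particles is of smaller order. Note also that $Q$ does not depend on $\sigma$.
\end{rem}

\begin{rem}
The assumption contains no smallness condition. Let $\Phi$ be the potential of
$\sE[m]$. Then $\tilde n=ne^\Phi$ satisfies
\[
(\partial_t+v\cdot\nabla_x+\sE[m]\cdot\nabla_v)\tilde n
=\sigma(\Delta_v-v\cdot\nabla_v)\tilde n+(\partial_t\Phi)\tilde n.
\]
By the maximum principle for $\tilde n$ and its derivatives, the assumption
propagates from $t=0$ as long as $\Phi$ and $\partial_t\Phi$ stay smooth. For
spatially homogeneous data, for instance, it holds for every $T$. See
\cite{Bouchut} for the global regularity theory in the whole space.
\end{rem}

The theorems follow from four further results, for which we need some
notation. Throughout, $N$ is large. We write $a\lesssim b$ if $a\leqslant Cb$
with $C$ independent of $N$ and $t$. Unless stated otherwise, $C$ may depend
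on $k$ and on fixed exponents. We write $a\prec b$ if
$a\lesssim N^\varepsilon b$ for every $\varepsilon>0$. A quantity is
\emph{negligible} if it is $O(N^{-s})$ for every $s$. We fix a smooth function
$\zeta$ with values in $[0,1]$ that equals $0$ on $[0,1/2]$ and $1$ on
$[1,\infty)$.

Let $I$ be a finite set of indices; when $I=[k]$ we use the subscript $k$.
With $x_{ij}=x_i-x_j$ and $v_{ij}=v_i-v_j$, define the energies and the
\emph{Gibbs weight}
\[
U_I=\frac1N\sum_{i<j}W(x_{ij}),\qquad
\En_I=1+U_I+\frac12\sum_i|v_i|^2,\qquad
\gamma_I=e^{-U_I}\prod_iM(v_i)\dd z_i.
\]
The norm of $L^p([0,T]\times\X^I,\dd t\otimes\gamma_I)$ is denoted by
$\|\cdot\|_p$, and $\iint$ is the integral for this measure. Put
$\nabla_{ij}=\nabla_{v_i}-\nabla_{v_j}$,
$\nabla_i^*J_i=v_i\cdot J_i-\Div_{v_i}J_i$ and
$\nabla_v^*J=\sum_i\nabla_i^*J_i$. Define
\[
\mathcal T_I=\sum_iv_i\cdot\nabla_{x_i}
+\frac1N\sum_{i<j}K(x_{ij})\cdot\nabla_{ij},\qquad
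\cL_I=-\mathcal T_I-\sigma\nabla_v^*\nabla_v.
\]
The operator $\mathcal T_I$ is antisymmetric for $\gamma_I$, and
$\mathcal T_I\En_I=0$. We write $\cL^0_I$ for $\cL_I$ without the force terms.

An additional particle carries the index $*$, and $I*=I\cup\{*\}$. Let
$\chi_j=e^{-W(x_{j*})/N}$ and $\chi^I=\prod_{j\in I}\chi_j$, so that
$\gamma_{I*}=\chi^I\gamma_I\otimes\gamma_1\leqslant\gamma_I\otimes\gamma_1$.
For a function $u$ of $z_1,\dots,z_k,z_*$ and a set $D\subset\X$, put
\[
\sC_iu=\int K(x_{i*})\,u\,\gamma_1(\dd z_*),\qquad
\cK_Du=\int\1_D(x_{1*},v_{1*})\frac{|u|}{|x_{1*}|^2}\,
\chi^{[k]}\gamma_1(\dd z_*),\qquad \cK=\cK_\X.
\]

We begin with the Morawetz inequality. It controls the quantity
\[
\tn u_p^p=\sup_{t\leqslant T}\int|u|^p\dd\gamma_k
+\iint|u|^{p-2}|\nabla_vu|^2
+\sum_{i<j}\sup_{0<r\leqslant1}\iint w_{ij}^r|u|^p,
\]
where
\[
w^r_{ij}=\En_k^{-1/2}\biggl(\frac{|v_{ij}|^2}{r}\1_{|x_{ij}|\leqslant r}
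+\frac{|x_{ij}\times v_{ij}|^2}{|x_{ij}|^3}+\frac1{N|x_{ij}|^2}\biggr).
\]

\begin{thm}\label{thm:morawetz}
Let $p\geqslant2$ and $k\geqslant1$. Let $u$ be bounded and weakly continuous
in time. Suppose that, off the diagonals $\{x_i=x_j\}$,
\[
\partial_tu=\cL_ku+\nabla_v^*(\sV u+J)+S,
\]
where $S$ is locally square integrable there and the linear operator $\sV$ is
bounded on $L^p(\gamma_k)$ uniformly in $t$ and $N$. Then
\[
\tn u_p^p\lesssim\|u(0)\|_{L^p(\gamma_k)}^p+\|J\|_p^p+\iint|u|^{p-1}|S|.
\]
\end{thm}

\begin{cor}\label{cor:trace}
Let $r,a\in(0,1]$ and $D_r=\{r/2<|x|\leqslant r\}$.
\begin{enumerate}
\item[(i)] If $p>2$, then
$\|\En_k^{-1}\cK_{\{|x|\leqslant r\}}u\|_p\lesssim r^{1-2/p}\tn u_p$ for $u$
on $\X^{k+1}$, and
$\|\En_k^{-1}\1_{|x_{ij}|\leqslant r}u\|_p\lesssim r^{1/(2p)}\tn u_p$ for $u$
on $\X^k$.
\item[(ii)] For $u$ on $\X^2$,
\begin{gather*}
\|\cK_{D_r}u\|_2\lesssim\min\bigl(1,(Nr)^{1/4}\bigr)\tn u_2,\qquad
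\|\cK_{D_r\cap\{|v|\leqslant a\}}u\|_2\lesssim a^{1/2}\tn u_2,\\
\|\cK u\|_2\lesssim(\log N\log\log N)^{1/2}\tn u_2.
\end{gather*}
\item[(iii)] For $u$ on $\X^2$ and any $f(x,v)$ that vanishes when $|v|<a/2$,
\[
\iint\frac{|f(x_{12},v_{12})|}{|x_{12}|^2}|u|\lesssim\frac{\log N}{a}\,\tn u_2
\sup_x\Bigl(\int|f(x,v)|^2e^{-|v|^2/8}\dd v\Bigr)^{1/2}.
\]
\end{enumerate}
\end{cor}

To bound the marginals on all of $[0,T]$, we kill the process quickly whenever
its coarse-grained field is too large. Let
\[
R=N^{-1/400},\qquad \theta(x)=(|x|+R)^{-2},\qquad
\cB=\Bigl\{\max_x\frac1N\sum_{j}\theta(x-x_j)\geqslant C_1\Bigr\},
\]
with $C_1=1+\sup n\int_{\T^3}|x|^{-2}\dd x$. Let
$\omega_t=\exp\bigl(-N^2\int_0^t\1_\cB(Z_s)\dd s\bigr)$. Define $h_k(t)$,
$0\leqslant k\leqslant N$, by
\[
\Expect[\omega_t\varphi(Z^1_t,\dots,Z^k_t)]=\int\varphi\,h_k(t)\dd\gamma_k,
\]
and let $\mu_t=N^{-1}\sum_i\delta_{Z^i_t}$.

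\begin{prop}\label{prop:apriori}
We have $m_0^{\otimes N}(\Omega)=1-O(1/N)$. For the prepared law, the
following holds.
\begin{enumerate}
\item[(i)] The density of $m^{N,k}_t$ with respect to $\gamma_k$ is at most
$C^N$. For fixed $k$ and $q<\infty$,
$\sup_t\|h_k(t)\|_{L^q(\gamma_k)}+\|\nabla_vh_k\|_2\lesssim1$.
\item[(ii)] Outside an event of negligible probability, $\omega_T=1$ and
$|\langle\varphi,\mu_t-m_t\rangle|\leqslant
N^{-1/800}\|\varphi\|_{W^{1,\infty}}$ for all $\varphi$ and all
$t\leqslant T$.
\end{enumerate}
\end{prop}

\begin{rem}
Part (i) uses the weighted estimate of \cite{BJS}. Jiang and Wu
\cite{JiangWu2} reach arbitrary times by a bounded modification of the far
field. Killing serves the same purpose here, and it changes the hierarchy only
by a negligible source. The proof of (ii) uses a mollified empirical measure,
as in \cite{Oelschlager}.
\end{rem}

Write $h_A$ for $h_{|A|}$ evaluated at $(z_i)_{i\in A}$. Put $n_i=n(t,z_i)$
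and $n^A=\prod_{i\in A}n_i$. The \emph{correlations} are
\begin{equation}\label{eq:def-e}
e_I=\sum_{A\subset I}(-n)^{I\setminus A}h_A,
\qquad\text{so that}\qquad h_I=\sum_{A\subset I}n^{I\setminus A}e_A.
\end{equation}
Let $\sV_1u=\sE[m]u+\sE[uM]n$ and $Y=\nabla_{12}(n_1n_2)$.

\begin{prop}\label{prop:corr}
For the prepared law and every fixed $k\geqslant3$,
\[
\sup_{t\leqslant T}\|e_k(t)\|_{L^2(\gamma_k)}\lesssim N^{-11/10}.
\]
The first two correlations satisfy
\begin{align}
\partial_te_1&=\cL_1e_1
+\nabla_v^*\bigl(\sV_1e_1+\sC_1(\chi_1e_2)+J_1\bigr)+S_1,\label{eq:e1}\\
\partial_te_2&=\cL_2e_2+\nabla_v^*(\sV_2e_2+J_2)
-\frac1NK(x_{12})\cdot(Y+Y')+S_2.\label{eq:e2}
\end{align}
Here $\sV_2$ is bounded on $L^2(\gamma_2)$ uniformly in $t$ and $N$,
\[
\|e_k(0)\|_{L^2(\gamma_k)}+\|J_k\|_2+\|S_k\|_2\lesssim1/N
\qquad\text{for }k=1,2,
\]
and $|Y'|\leqslant y(t,z_1)+y(t,z_2)$ with $\|y\|_2\lesssim N^{-1/2}$.
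\end{prop}

\subsection*{Perspectives}

Our results keep $\sigma>0$, $T$ and $k$ fixed. They identify the collision
operator as the first correction to the mean field limit. They do not reach
the time $N/\log N$ at which its accumulated effect would be of order one;
this would require $\sigma$ to vanish with $N$. We expect the next term of the
expansion to be of order $1/N$ and to combine Rutherford scattering with
Lenard--Balescu screening. Proposition~\ref{prop:corr} shows that
three-particle correlations are smaller than this term by a power of $N$.

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:entropy}}

The two initial laws are at distance $O(1/N)$ in total variation, and the
dynamics does not increase this distance. It is therefore enough to treat the
prepared law. We construct an approximation of $e_2$, estimate its error,
compute its flux, and conclude. In this section $x=x_{12}$, $v=v_{12}$, and
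\[
L=\log N,\qquad a=L^{-2},\qquad r_-=L^{10}/N,\qquad r_+=L^{-30}.
\]

\proofstep{Step 1: An approximate pair correlation}
Let $P_s=e^{s\Delta}$ on $\T^3$. The force is minus the time integral of the
gradient of the heat kernel. The Gaussian bounds on that kernel give
\begin{equation}\label{eq:heat}
|\nabla^lP_sK|\lesssim e^{-s}(|x|+\sqrt s)^{-2-l}\quad(l=0,1),\qquad
|K-P_sK|\lesssim|x|^{-2}\min(1,\sqrt s/|x|).
\end{equation}
Define
\[
K^\flat=(P_{r_-^2}-P_{r_+^2})K,\qquad Y^\flat=\zeta(|v|/a)Y,\qquad
\Gamma(x,v)=\int_0^\infty(P_{2\sigma s^3/3}K^\flat)(x-sv)\dd s.
\]
Our approximation of $e_2$ is $-N^{-1}\Gamma\cdot Y^\flat$. For
$\xi\in2\pi\mathbb Z^3\setminus\{0\}$, the Fourier coefficient of $\Gamma$ in
$x$ is $-i\xi|\xi|^{-2}\lambda(\xi)G_\xi(v)$, where
\[
\lambda(\xi)=e^{-r_-^2|\xi|^2}-e^{-r_+^2|\xi|^2},\qquad
G_\xi(v)=\int_0^\infty e^{-is\xi\cdot v-\frac23\sigma s^3|\xi|^2}\dd s.
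\]
We have $|\lambda|+|\xi||\nabla\lambda|\lesssim\min(1,r_+^2|\xi|^2)$. Since
$(i\xi\cdot v-2\sigma\Delta_v)G_\xi=1$,
\begin{equation}\label{eq:Gamma}
v\cdot\nabla_x\Gamma-2\sigma\Delta_v\Gamma=K^\flat.
\end{equation}
The function $G_\xi$ depends only on the component of $v$ along $\xi$. By
Plancherel, its squared $L^2$ norm in that variable is $C|\xi|^{-5/3}$. Hence,
for every fixed $l$,
\begin{equation}\label{eq:Gamma-L2}
\int(1+|v_1|+|v_2|)^l|\Gamma|^2\dd\gamma_1^{\otimes2}
\lesssim\sum_\xi\lambda(\xi)^2|\xi|^{-11/3}\lesssim r_+^{2/3}=L^{-20}.
\end{equation}

We also need bounds at fixed $x$. Let $|v|\geqslant a/2$ and
$d_s=|x-sv|+r_-$, with the distance taken on the torus. Cutting the path
$s\mapsto x-sv$ into segments of length at most one gives
$\int_0^1d_s^{-2}\dd s\lesssim1/(ar_-)$. By \eqref{eq:heat} and
Cauchy--Schwarz,
\[
|\Gamma|\lesssim\frac1{ar_-},\qquad
|\nabla_v\Gamma|^2\lesssim1+\Bigl(\int_0^1\frac{s\dd s}{d_s^3}\Bigr)^2
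\lesssim1+\frac1{ar_-}\int_0^1\frac{s^2\dd s}{d_s^4}.
\]
For $s\leqslant1$, the change of variable $v\mapsto sv$ shows that
$\int d_s^{-4}e^{-|v|^2/8}\dd v\lesssim\min(r_-^{-4},s^{-3}r_-^{-1})$.
Therefore, uniformly in $x$,
\begin{equation}\label{eq:Gamma-sup}
\sup_{|v|\geqslant a/2}|\Gamma|\lesssim\frac{L^2}{r_-},\qquad
\int_{|v|\geqslant a/2}|\nabla_v\Gamma|^2e^{-|v|^2/8}\dd v
\lesssim\frac{L^3}{r_-^2}.
\end{equation}

\proofstep{Step 2: The error}
By \eqref{eq:Gamma},
\[
(\partial_t-\cL_2^0)(\Gamma\cdot Y^\flat)=K^\flat\cdot Y^\flat
+\Gamma\cdot(\partial_t-\cL^0_2)Y^\flat
+\sigma(v\cdot\nabla_v\Gamma)\cdot Y^\flat
-2\sigma\nabla_v\Gamma:\nabla_{12}Y^\flat.
\]
In the last two terms we move the derivative off $\Gamma$, using
$f\cdot\nabla_{v_1}\Gamma=(\nabla_1^*f)\Gamma-\nabla_1^*(f\Gamma)$. All the
resulting coefficients are bounded by $L^4$ times a polynomial in the
velocities. By \eqref{eq:Gamma-L2}, the last three terms thus have the form
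$\nabla_v^*J+S$ with $\|J\|_2+\|S\|_2\lesssim1$.

Let $u=e_2+N^{-1}\Gamma\cdot Y^\flat$. This function is bounded, and by
\eqref{eq:e2} it solves
\[
\partial_tu=\cL_2u+\nabla_v^*(\sV_2u+J)+S-\frac1N(S'+S''+S'''),
\]
where now $\|u(0)\|_{L^2(\gamma_2)}+\|J\|_2+\|S\|_2\lesssim1/N$ and
\[
S'=K\cdot Y-K^\flat\cdot Y^\flat,\qquad S''=K\cdot Y',\qquad
S'''=-\frac1NK\cdot\nabla_{12}(\Gamma\cdot Y^\flat).
\]
By \eqref{eq:heat},
\[
|S'|\lesssim|x|^{-2}\bigl(\min(1,r_-/|x|)+\min(1,|x|^2/r_+^2)
+\1_{|v|\leqslant a}\bigr).
\]
Sum the first two bounds of Corollary~\ref{cor:trace}(ii) over dyadic $r$. The
scales below $1/N$ contribute $O(1)$. Above $1/N$, the first two terms
contribute $O(\log L)$ and the third $O(La^{1/2})=O(1)$. Thus
$\iint|S'||u|\lesssim\log L\,\tn u_2$. By the last bound of
Corollary~\ref{cor:trace}(ii), applied with either particle integrated out,
$\iint|S''||u|\lesssim LN^{-1/2}\tn u_2$. Finally, we apply
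Corollary~\ref{cor:trace}(iii) to
$f=(|\nabla_v\Gamma|+L^2|\Gamma|)\1_{|v|\geqslant a/2}$. With
\eqref{eq:Gamma-sup} this gives
$\iint|S'''||u|\lesssim L^7(Nr_-)^{-1}\tn u_2=L^{-3}\tn u_2$.

Theorem~\ref{thm:morawetz} applies, and its right side is finite because $u$
is bounded. It yields $\tn u_2^2\lesssim N^{-2}+N^{-1}\log L\,\tn u_2$. Using
\eqref{eq:Gamma-L2} and Corollary~\ref{cor:trace}(ii), we obtain
\begin{equation}\label{eq:error}
\sup_t\|e_2(t)\|_{L^2(\gamma_2)}\lesssim\frac{\log L}N,\qquad
\|\sC_1(\chi_1u)\|_2\lesssim\epsilon_N:=\frac{L^{1/2}(\log L)^{3/2}}N.
\end{equation}

\proofstep{Step 3: The collision flux}
We compute
\[
F(t,z_1)=\int e^{-W(x)/N}K(x)\,(\Gamma\cdot Y^\flat)\,\gamma_1(\dd z_2)
\]
up to errors that are $O(1)$ in $L^2(\gamma_1)$. We have
$\int|K|(1-e^{-W/N})\dd x\lesssim L/N$, so by \eqref{eq:Gamma-sup} the
exponential may be dropped. The function $|x||K(x)|$ is square integrable, so
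by \eqref{eq:Gamma-L2} we may also replace $x_2$ by $x_1$ in $Y^\flat$. Put
\[
b(v)=Y^\flat(t,x_1,v_1,x_1,v_1-v)M(v_1-v),\qquad\hat\xi=\xi/|\xi|.
\]
By Parseval, what remains is
\begin{equation}\label{eq:sum}
\sum_{\xi\ne0}\frac{\lambda(\xi)}{|\xi|^2}\,\hat\xi\otimes\hat\xi
\int\frac{G_\xi+G_{-\xi}}2\,b\dd v.
\end{equation}
The Fourier transform of $b$ satisfies
$|\widehat b(\eta)|\lesssim L^4(1+|\eta|)^{-2}$. Since
$1-e^{-y}\leqslant y^{1/4}$,
\[
\int\frac{G_\xi+G_{-\xi}}2\,b\dd v
=\frac1{2|\xi|}\int_\R\widehat b(s\hat\xi)\,
e^{-\frac23\sigma|s|^3/|\xi|}\dd s
=\frac\pi{|\xi|}\int_{\xi^\perp}b+O(L^4|\xi|^{-5/4}).
\]
The errors contribute $O(L^4r_+^{1/4})=O(1)$ to \eqref{eq:sum}. The function
$\Psi(\hat\xi)=\pi\,\hat\xi\otimes\hat\xi\int_{\xi^\perp}b$ has Lipschitz norm
$O(L^2(1+|v_1|))$ on the sphere. The gradient of $\lambda|\xi|^{-3}\Psi$ is
therefore $O\bigl(L^2(1+|v_1|)\min(1,r_+^2|\xi|^2)|\xi|^{-4}\bigr)$. Replacing
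the sum by $(2\pi)^{-3}\int\dd\xi$ thus costs $O(L^2r_+(1+|v_1|))$. In polar
coordinates,
\[
\int_0^\infty\bigl(e^{-r_-^2s^2}-e^{-r_+^2s^2}\bigr)\frac{\dd s}s
=\log\frac{r_+}{r_-}=L-40\log L,\qquad
\int_{\mathbb S^2}\Psi=\pi^2\int\frac{\Pi(v)}{|v|}\,b(v)\dd v.
\]
Removing the cutoff $\zeta(|v|/a)$ changes the last integral by $O(a^2)$.
Hence $F=-Lj+O(\log L)$, where $j$ is the bounded function
\[
j(t,z_1)=-\frac1{8\pi}\int\frac{\Pi(v_{12})}{|v_{12}|}\,
Y(t,x_1,v_1,x_1,v_2)M(v_2)\dd v_2.
\]
Together with \eqref{eq:error}, this proves
\begin{equation}\label{eq:flux}
\Bigl\|\sC_1(\chi_1e_2)-\frac LNj\Bigr\|_2\lesssim\epsilon_N.
\end{equation}

\proofstep{Step 4: Conclusion}
Since $\Pi(v)v=0$, we have $M\nabla_v^*j=Q(m)$. Equation \eqref{eq:corrector}
for $g=c/M$ therefore reads
\begin{equation}\label{eq:g}
\partial_tg=\cL_1g+\nabla_v^*(\sV_1g+j),\qquad g(0)=0.
\end{equation}
The operator $\sV_1$ is bounded on $L^2(\gamma_1)$ because $K\in L^1$. By
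\eqref{eq:e1} and \eqref{eq:flux}, the $L^2$ energy estimate gives
$\sup_t\|e_1-\frac LNg\|_{L^2(\gamma_1)}\lesssim\epsilon_N$.

The number $e_0=\Expect[\omega_t]$ differs negligibly from $1$. Moreover
$0\leqslant1-e^{-U_k}\leqslant U_k$, and $W\in L^2$ gives
$\|U_kf(z_i)\|_{L^2(\gamma_1^{\otimes k})}\lesssim N^{-1}\|f\|_{L^2(\gamma_1)}$.
So \eqref{eq:def-e}, \eqref{eq:error} and Proposition~\ref{prop:corr} show
that, in $L^2(m_t^{\otimes k})$ and uniformly in $t$,
\begin{equation}\label{eq:expansion}
f_N:=\frac{e^{-U_k}h_k}{n^{[k]}}
=1+\sum_{i\in[k]}\frac{e_1(z_i)}{n_i}+O\Bigl(\frac{\log L}N\Bigr)
=1+\frac LN\sum_{i\in[k]}\frac{c_t}{m_t}(z_i)+O(\epsilon_N).
\end{equation}
By Proposition~\ref{prop:apriori},
$m^{N,k}_t/m_t^{\otimes k}=f_N+f_N'\leqslant C^N$, where $f_N'\geqslant0$ has
negligible integral. The last expression in \eqref{eq:expansion} gives the
first claim of Theorem~\ref{thm:main}. The middle expression, compared with
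the $k$th tensor power of the case $k=1$, gives the second.

For Theorem~\ref{thm:entropy}, write the entropy as
$\int\phi(f_N+f'_N)\dd m_t^{\otimes k}$ with $\phi(s)=s\log s-s+1$. Since
$\phi'=\log$,
\[
|\phi(f_N+f_N')-\phi(f_N)|\lesssim Nf_N'+\sqrt{f_N'},
\]
so $f_N'$ may be dropped. The function $\phi(1+s)/s^2$ is bounded and
continuous on $[-1,\infty)$, with value $1/2$ at $0$. By \eqref{eq:expansion},
$(N/L)(f_N-1)$ converges in $L^2$ to $\sum_i(c_t/m_t)(z_i)$. Hence
$(N/L)^2\int\phi(f_N)\dd m_t^{\otimes k}$ converges to half the squared norm
of this sum. Its terms are orthogonal because $\int c_t=0$.\qed

\section{Proof of Theorem~\ref{thm:morawetz} and Corollary~\ref{cor:trace}}

\proofstep{Step 1: Energy identity}
We may assume that the right side of the claimed inequality is finite. Put
$J'=\sV u+J$. For smooth $\psi$ with compact support off the diagonals,
\begin{equation}\label{eq:identity}
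\frac{\dd}{\dd t}\int\psi|u|^p\dd\gamma_k
=\int\Bigl((\mathcal T_k\psi)|u|^p
-p\nabla_v(\psi|u|^{p-2}u)\cdot(\sigma\nabla_vu-J')
+p\psi|u|^{p-2}uS\Bigr)\dd\gamma_k.
\end{equation}
To justify this, mollify $u$ in $z$. The coefficients are smooth near the
support of $\psi$, so the commutators tend to zero in $L^2_{\mathrm{loc}}$ by
Friedrichs' lemma. The local energy estimate gives
$\nabla_vu\in L^2_{\mathrm{loc}}$, and one can pass to the limit.

We use \eqref{eq:identity} for functions $\psi$ such that $\psi$ and
$\nabla_v\psi$ are bounded and $\mathcal T_k\psi\in L^1(\gamma_k)$. For these,
multiply $\psi$ by $(1-\zeta(\En_k/s))^2$ and let $s\to\infty$, treating
$\psi=1$ first. This cutoff has compact support off the diagonals, it is
annihilated by $\mathcal T_k$, and its velocity gradient is $O(s^{-1/2})$.

Let $\Theta$ denote the right side of the claimed inequality. The choice
$\psi=1$, Young's inequality and Gr\"onwall's lemma give
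\begin{equation}\label{eq:basic}
\sup_t\int|u|^p\dd\gamma_k+\iint|u|^{p-2}|\nabla_vu|^2+\|J'\|_p^p
\lesssim\Theta.
\end{equation}
We also record that, uniformly in $v_0\in\R^3$,
\begin{equation}\label{eq:hardy}
\int\bigl(|v|^2+|v-v_0|^{-2}\bigr)f^2M\dd v
\lesssim\int\bigl(f^2+|\nabla f|^2\bigr)M\dd v.
\end{equation}
The first part is an integration by parts, and the second is Hardy's
inequality for $f\sqrt M$. Taking $f=|u|^{p/2}$ gives
$\iint\sum_i|v_i|^2|u|^p\lesssim\Theta$.

\proofstep{Step 2: The multiplier}
For $0<r\leqslant1$, let $\phi_r$ be the function
$(r^2+|x|^2)^{1/2}$ multiplied by a fixed smooth radial cutoff that equals $1$
on $\{|x|\leqslant1/4\}$ and is supported in $\{|x|<1/2\}$. As a periodic
function it satisfies $|\nabla\phi_r|\leqslant C$ and
$\nabla^2\phi_r\geqslant-C$, uniformly in $r$. Take
\[
\psi=\En_k^{-1/2}\sum_{i<j}\nabla\phi_r(x_{ij})\cdot v_{ij}.
\]
Both $\psi$ and $\nabla_v\psi$ are bounded uniformly in $r$ and $N$. Hence
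\eqref{eq:identity} and \eqref{eq:basic} give
$\iint(\mathcal T_k\psi)|u|^p\lesssim\Theta$. Since $K$ is odd,
\[
\En_k^{1/2}\,\mathcal T_k\psi
=\sum_{i<j}v_{ij}\cdot\nabla^2\phi_r(x_{ij})v_{ij}
+\frac1N\sum_{i<l}\sum_{j\in[k]}K(x_{il})\cdot
\bigl(\nabla\phi_r(x_{ij})-\nabla\phi_r(x_{lj})\bigr).
\]
Here we use repulsion. The lower bound on $\nabla^2\phi_r$ implies
$x_{il}\cdot(\nabla\phi_r(x_{ij})-\nabla\phi_r(x_{lj}))\geqslant-C|x_{il}|^2$.
So every term of the double sum is at least $-C/|x_{il}|$. Computing the
Hessian and the terms with $j=l$ explicitly, we find
\begin{multline*}
\En_k^{1/2}\,\mathcal T_k\psi\geqslant\sum_{i<j}\biggl(
\frac{r^2|v_{ij}|^2+|x_{ij}\times v_{ij}|^2}{(r^2+|x_{ij}|^2)^{3/2}}
+\frac1{4\pi N|x_{ij}|(r^2+|x_{ij}|^2)^{1/2}}-\frac C{N|x_{ij}|}\biggr)\\
-C\Bigl(1+\sum_i|v_i|^2\Bigr).
\end{multline*}
First let $r\to0$ by Fatou's lemma, and use
$C/|x|\leqslant1/(8\pi|x|^2)+C'$. This bounds the contributions of the last
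two terms of $w^r_{ij}$ by $C\Theta$. In particular the terms $C/(N|x_{ij}|)$
are under control, and the same inequality at fixed $r$ then bounds the first
term of $w^r_{ij}$. This proves Theorem~\ref{thm:morawetz}.

\proofstep{Step 3: Proof of the corollary}
Write $(x,v)=(x_{1*},v_{1*})$. For $l\geqslant0$ we have
$\chi^{[k]}\En_{k+1}^l\lesssim\En_k^l(1+|v_*|)^{2l}$. H\"older's inequality in
$z_*$, with the first term of $w^r_{1*}$ as weight, gives
\[
\cK_{D_r}u\lesssim r^{-2}\,r^{1/p}\,r^{3(1-1/p)}\,\En_k^{1/(2p)}
\Bigl(\int w_{1*}^r|u|^p\chi^{[k]}\gamma_1(\dd z_*)\Bigr)^{1/p},
\]
because $|v|^{-2/(p-1)}$ is locally integrable. The power of $r$ is $1-2/p$,
and summing over dyadic scales proves the first bound in (i). For the second,
use $w^r_{ij}$ on $\{|v_{ij}|>r^{1/4}\}$ and \eqref{eq:hardy} on the
complement. This gives
$\iint\En_k^{-1/2}\1_{|x_{ij}|\leqslant r}|u|^p\lesssim r^{1/2}\tn u_p^p$.

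Now let $k=1$ and $p=2$. By Cauchy--Schwarz, for any $D$ and $r$,
\[
\|\cK_Du\|_2^2\leqslant\tn u_2^2\,
\sup_{z_1}\int_D\frac{\chi_1\gamma_1(\dd z_*)}{|x|^4w^r_{1*}}.
\]
On $D_r$ we have
\begin{equation}\label{eq:weight}
\En_2^{1/2}w^r_{1*}\geqslant
\max\Bigl(\frac{|v|^2}r,\frac{|v|}{r\sqrt{Nr}}\Bigr).
\end{equation}
The integral $\int(1+|v_1|)(1+|v_*|)|v|^{-l}M(v_*)\dd v_*$ is bounded
uniformly in $v_1$ for $l=1,2$. For $l=2$, its part over $\{|v|\leqslant a\}$
is $O(a)$. This proves the first two bounds in (ii).

For the third, let $\varepsilon=1/\log N$. The shells below $1/N$ contribute
$O(\tn u_2)$ in total. The cone $\{|x\times v|\leqslant\varepsilon|x||v|\}$
occupies a fraction $O(\varepsilon^2)$ of each shell. On the remaining shells
it therefore contributes $O(\varepsilon\log N)\tn u_2$. Outside the cone we
use the second term of $w^r_{1*}$, on all scales at once, together with
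\[
\int_{|x|\geqslant1/N,\ |x\times v|>\varepsilon|x||v|}
\frac{\dd x}{|x|\,|x\times v|^2}
\lesssim\frac{\log N\log(1/\varepsilon)}{|v|^2}.
\]
This proves (ii).

For (iii), apply Cauchy--Schwarz with the weight $w^r_{12}$ on each shell. The
integral of $\En_2^{1/2}e^{-U_2}M(v_1)M(v_2)$ over $v_1+v_2$ is
$O(e^{-|v_{12}|^2/8})$. By \eqref{eq:weight}, the shell $D_r$ then gives the
factor $a^{-1}\min(1,(Nr)^{1/4})$. These factors sum to $O(a^{-1}\log N)$.\qed

\section{Proof of Proposition~\ref{prop:apriori}}

The first two steps prove (i), and the last two prove (ii).

\proofstep{Step 1: The initial law}
Let $\Omega'=\{\min_{i\ne j}|x_{ij}|\geqslant1/N\}$. A union bound gives
$m_0^{\otimes N}(\Omega')=1-O(1/N)$. Given $x_i$, the variables
$N^{-1}W(x_{ij})\1_{|x_{ij}|\geqslant1/N}$, $j\ne i$, are independent and
bounded by a constant. Their means sum to $O(1)$ and their second moments to
$O(1/N)$. The Laplace transform of their sum at $s>0$ is thus at most
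$\exp(Cs+Cs^2e^{Cs}/N)$. Take $s=(\log N)/(2C)$. For $C_0$ large, Markov's
inequality gives
\begin{equation}\label{eq:Omega}
m_0^{\otimes N}(\Omega'\setminus\Omega)\leqslant N^{-10}.
\end{equation}
On $\Omega$ we have $U_k\leqslant C_0k$. Hence $h_k(0)\leqslant C^k$ for all
$k\leqslant N$, with $C$ independent of $k$. Since $\gamma_N$ is invariant,
the law of $Z_t$ stays below $C^N\gamma_N$. As $W\geqslant0$, its marginals
are below $C^N\gamma_k$.

\proofstep{Step 2: Bounds on the marginals}
Define $h_k^\cB\leqslant h_k$ in the same way as $h_k$, with
$\omega_t\1_\cB(Z_t)$ in place of $\omega_t$. By It\^o's formula, off the
diagonals,
\begin{equation}\label{eq:bbgky}
\partial_th_k=\cL_kh_k+\sum_{i\in[k]}\nabla_i^*J_i-N^2h_k^\cB,\qquad
J_i=\Bigl(1-\frac kN\Bigr)\sC_i(\chi^{[k]}h_{k+1}).
\end{equation}
The flux $J_i$ is the density associated with the weight
$\omega_tN^{-1}\sum_{j>k}K(X_t^i-X_t^j)$. Since
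$|K|\lesssim\theta+|x|^{-2}\1_{|x|\leqslant R}$, the definition of $\cB$ gives
\[
|J_1|\lesssim h_k+R^{-2}h_k^\cB+\cK_{\{|x|\leqslant R\}}h_{k+1},
\]
and similarly for the other $J_i$. Fix $q\geqslant4$, and let
$y_k=\int h_k^q\dd\gamma_k$ and $y_{N+1}=0$. By H\"older's inequality, the
$q$th power of the last term has integral at most $CR^{q-3}y_{k+1}$. By
\eqref{eq:identity} with $\psi=1$,
\[
y_k'\leqslant C\sum_{i\in[k]}\int h_k^{q-2}|J_i|^2\dd\gamma_k
-qN^2\int h_k^{q-1}h_k^\cB\dd\gamma_k.
\]
The killing term absorbs the contribution of $R^{-2}h_k^\cB$, because
$kR^{-4}=o(N^2)$. We obtain
\[
y_k'\leqslant Ck(y_k+R^{q-3}y_{k+1}),\qquad y_k(0)\leqslant C^k,\qquad
k\in[N],
\]
with $C$ independent of $k$ and $N$. Let $\bar y$ solve
$\bar y'=C(\bar y+R^{q-3}\bar y^2)$ with $\bar y(0)=C$. Since $R\to0$, it is
bounded on $[0,T]$ uniformly in large $N$. Downward induction gives
$y_k\leqslant\bar y^k$. This proves the $L^q$ bounds. By H\"older's inequality
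they imply $\|J_i\|_2\lesssim1$ for fixed $k$, and \eqref{eq:identity} with
$p=2$ then bounds $\|\nabla_vh_k\|_2$.

\proofstep{Step 3: Counting close particles}
Let $\tau$ be the first time at which $Z_t$ belongs to the closed set $\cB$.
Let $\Lambda_t$ be the least $\Lambda\geqslant1$ for which the following hold
at time $t$:
\begin{itemize}
\item all speeds are at most $\Lambda$;
\item each ball of $\T^3$ of radius $r>0$ contains at most $\Lambda(1+Nr^3)$
particles;
\item for $r\leqslant N^{-1/3}$, at most $\Lambda(1+N^2r^3)$ pairs are within
distance $r$.
\end{itemize}
We claim that for every integer $l$,
\begin{equation}\label{eq:Lambda}
\sup_{t\leqslant T}\Expect[\omega_t\Lambda_t^l]\prec1.
\end{equation}
By (i), a single speed has bounded moments of all orders, which handles the
first condition. Also by (i), the positions of a fixed number of particles lie
in a set of volume $s\geqslant N^{-C}$ with $\omega_t$-weighted probability
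$\prec s$. The $l$th moment of the number of particles in a fixed ball is
therefore $\prec(1+Nr^3)^l$. The $l$th moment of the number of close pairs is
a sum over graphs with at most $l$ edges. Using a spanning tree, a connected
component with $j\geqslant2$ vertices contributes
$N^jr^{3(j-1)}\leqslant N^2r^3$. This moment is thus $\prec(1+N^2r^3)^l$. It
suffices to consider dyadic radii $r\geqslant1/N$ and $O(N^3)$ centers. As $l$
is arbitrary, \eqref{eq:Lambda} follows.

\proofstep{Step 4: The mollified empirical measure}
Let $\eta(x,v)=R^{-36}\eta_0(x/R^4,v/R^8)$, where $\eta_0$ is a smooth
probability density supported in the unit ball. We discard the particles that
are undergoing a close collision, by setting
\[
\alpha_i=\zeta\Bigl(N^{3/4}\min_{j\ne i}|X^i-X^j|\Bigr),\qquad
\eta_i=\eta(\cdot-Z^i),\qquad\nu=\frac1N\sum_i\alpha_i\eta_i.
\]
The weights $\alpha_i$ are locally Lipschitz in time. Let $F_i$ be the force
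on particle $i$, and let
$\mathcal A=-v\cdot\nabla_x+\sigma\Div_v(\nabla_v+v)$. It\^o's formula gives
\[
\dd\nu=\bigl(\mathcal A\nu-\Div_v(\sE[\nu]\nu)+\Div_vJ+S\bigr)\dd t
-\frac{\sqrt{2\sigma}}N\sum_i\alpha_i\nabla_v\eta_i\cdot\dd B^i,
\]
where
\[
J=\frac1N\sum_i\alpha_i\bigl(\sE[\nu]-F_i+V^i-v\bigr)\eta_i,\qquad
S=\frac1N\sum_i\bigl(\dot\alpha_i\eta_i
+\alpha_i(v-V^i)\cdot\nabla_x\eta_i\bigr).
\]
We estimate these terms for $t<\tau$, in the norm
$\|f\|^2=\int f^2(1+|v|^2)^2\dd z$.

Let $\ell=N^{-2/5}$. Write $F_i=F_i'+F_i''$, where $F_i''$ comes from the
particles within distance $\ell$ of $X^i$. The bound on pairs, summed over
dyadic distances between $N^{-3/4}/2$ and $\ell$, gives
\begin{equation}\label{eq:close}
\frac1N\sum_i\alpha_i|F_i''|\lesssim\Lambda N^{-2/5},\qquad
\#\{i:\alpha_i\ne1\}\lesssim\Lambda,\qquad
\frac1N\sum_i|\dot\alpha_i|\lesssim\Lambda^2N^{-1/4}.
\end{equation}
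The bound on balls gives, for every $x$,
\[
\frac1N\sum_{j:\,|x-X^j|\leqslant2R}(|x-X^j|+\ell)^{-2}
\lesssim\Lambda\Bigl(R+\frac1{N\ell^2}\Bigr)\lesssim\Lambda R.
\]
At distances larger than $R/2$ we have $|K|\lesssim\theta$ and
$|\nabla K|\lesssim R^{-3}$. It follows that
$\|\sE[\nu]\|_{L^\infty}\lesssim1+\Lambda R$, and that
$|\sE[\nu]-F_i'|\lesssim\Lambda R$ on the support of $\eta_i$.

Next, $|v||\nabla_x\eta|$ is at most $CR^4$ times a sum of boundedly many
small translates of $\eta$. So the second part of $S$ has norm
$O(R^4\|\nu\|)$. For the terms with $F_i''$ and $\dot\alpha_i$, we use
\eqref{eq:close} and $\|\eta_i\|\lesssim\Lambda^2R^{-18}$. Altogether, with
$u=\nu-m$,
\[
\|J\|+\|S\|\lesssim\Lambda^4R(1+\|u\|).
\]
The It\^o correction is $O(\Lambda^4R^{-52}/N)=O(\Lambda^4N^{-4/5})$. We also
have $2\langle u,\mathcal Au\rangle\leqslant-\sigma\|\nabla_vu\|^2+C\|u\|^2$
and $\|\sE[u]m\|\lesssim\|u\|$. Subtracting \eqref{eq:vpfp} and writing
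$\sE[\nu]\nu-\sE[m]m=\sE[\nu]u+\sE[u]m$, we get
\[
\dd\|u\|^2\leqslant C(1+\Lambda^8R^2)\|u\|^2\dd t+C\Lambda^8R^2\dd t
+\dd\mathcal M,\qquad
\dd\langle\mathcal M\rangle\lesssim\Lambda^4N^{-4/5}\|u\|^2\dd t.
\]
Stop at $\tau'=\tau\wedge T\wedge\inf\{t:\|u_t\|\geqslant1\}$. Outside an
event of negligible probability,
\[
\Lambda_0^8+\int_0^{\tau'}\Lambda_t^8\dd t\leqslant R^{-1/10},\qquad
\sup_{t\leqslant\tau'}|\mathcal M_t|\leqslant R^2,\qquad\|u_0\|\leqslant R.
\]
The first bound follows from \eqref{eq:Lambda}, since $\omega_t=1$ for
$t\leqslant\tau$. The second follows from \eqref{eq:Lambda} and the
Burkholder--Davis--Gundy inequality. For the third, the prepared law is at
most $2m_0^{\otimes N}$. The moment inequality for sums of independent
Hilbert-valued variables then gives
$\Expect\|\eta*(\mu_0-m_0)\|^{2l}\lesssim(R^{-36}/N)^l$. Moreover
$\|\eta*m_0-m_0\|\lesssim R^4$, and the discarded particles contribute
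$O(\Lambda_0^3R^{-18}/N)$.

Gr\"onwall's lemma now gives $\|u_t\|\lesssim R^{9/10}$ for
$t\leqslant\tau'$, so $\tau'=\tau\wedge T$. Integrating \eqref{eq:close} in
time gives $N^{-1}\sum_i(1-\alpha_i)\lesssim N^{-1/5}$ on the same interval.
Consequently, for $t\leqslant\tau\wedge T$,
\[
|\langle\varphi,\mu_t-m_t\rangle|\lesssim R^4\|\nabla\varphi\|_{L^\infty}
+N^{-1/5}\|\varphi\|_{L^\infty}
+R^{9/10}\bigl\|\sup_v|\varphi|\bigr\|_{L^2(\T^3)}.
\]
For $\varphi=\theta(x-\cdot)$, the three norms are $O(R^{-3})$, $O(R^{-2})$
and $O(R^{-1/2})$, so the right side tends to zero. Since
$\langle\theta(x-\cdot),m_t\rangle\leqslant C_1-1$, we conclude that
$Z_{\tau\wedge T}\notin\cB$. Thus $\tau>T$, and (ii) follows.\qed

\section{Proof of Proposition~\ref{prop:corr}}

Fix $p=2.01$. By Proposition~\ref{prop:apriori}(i) and H\"older's inequality,
each $e_k$ is bounded and
\begin{equation}\label{eq:crude}
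\sup_t\|e_k\|_{L^q(\gamma_k)}+\|\nabla_ve_k\|_2+\|\cK e_{k+1}\|_q\lesssim1,
\qquad q<\infty.
\end{equation}
The set $\{\En_k>N^\varepsilon\}$ has negligible measure. Hence, for functions
whose $L^{2p}$ norm is polynomially bounded, inserting or removing a power of
$\En_k$ in the $L^p$ norm costs a factor $N^\varepsilon$ and a negligible
error. We use this without further comment. The proof has five steps.

\proofstep{Step 1: Initial correlations}
Fix $A\subset[k]$ and condition $m_0^{\otimes N}$ on $(z_i)_{i\in A}$. The
probability that another particle lies within $1/N$ of these points is
$O(N^{-2})$. So the conditional probability of $\Omega'$ is
$m_0^{\otimes N}(\Omega')+O(N^{-2})$ if the points are $1/N$-separated, and
zero otherwise. By \eqref{eq:Omega}, the conditional probability of
$\Omega'\setminus\Omega$ is $O(N^{-10/p})$ in $L^p$. Thus, in $L^p(\gamma_A)$,
\[
h_A(0)=n^A\prod_{i<j\in A}\bigl(1+f(x_{ij})\bigr)+O(N^{-2}),\qquad
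f=e^{W/N}\1_{|x|\geqslant1/N}-1.
\]
The function $f$ is bounded, and $\|f\|_{L^p}\lesssim1/N$ because $p<3$. After
expanding the product, only the graphs on $[k]$ without isolated vertices
survive in \eqref{eq:def-e}. For $k\geqslant3$ they have at least two edges.
Hence $\|e_k(0)\|_{L^p(\gamma_k)}$ is $O(1/N)$ for $k=2$, and $O(N^{-2})$ for
all other $k\geqslant1$.

\proofstep{Step 2: The hierarchy}
Let $I=[k]$. For $P\subset I$, set
\[
e_I^P=\sum_{P\subset A\subset I}(-n)^{I\setminus A}h_A
=\sum_{P'\subset P}n^{P'}e_{I\setminus P'}.
\]
Equation \eqref{eq:vpfp} reads
$\partial_tn_1=\cL_1n_1+\nabla_1^*(n_1\sC_1n_*)$. Combining it with
\eqref{eq:bbgky}, we get
\begin{equation}\label{eq:hier}
\partial_te_I=\cL^0_Ie_I
-\frac1N\sum_{i<j}K(x_{ij})\cdot\nabla_{ij}e_I^{\{i,j\}}
+\sum_i\nabla_i^*F_i+S_k,
\end{equation}
where
\[
F_i=F_i^{\{i\}}-\frac1N\sum_{j\in I}F_i^{\{i,j\}}
-n_ie_{I\setminus i}\,\sC_in_*,\qquad
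F_i^P=\sum_{P\subset A\subset I}(-n)^{I\setminus A}\sC_i(\chi^Ah_{A*}).
\]
The source $S_k$ collects the killing terms $N^2h_A^\cB$. Each of them has
space-time integral $1-\Expect[\omega_T]$, which is negligible, and is at most
$N^2h_A$. By interpolation, $\|S_k\|_p$ is negligible.

Expand $\chi^A=\prod_{j\in I}\bigl(\chi_j+(1-\chi_j)\1_{j\notin A}\bigr)$.
This gives
\begin{equation}\label{eq:FP}
F_i^P=\sum_{O\subset I\setminus P}n^O\,
\sC_i\Bigl((\chi-1)^O\,\chi^{I\setminus O}\,e^{P*}_{(I\setminus O)*}\Bigr).
\end{equation}
The term $O=\varnothing$ of $F_i^{\{i\}}$ equals
\[
\sC_i(\chi^Ie_{I*})+(\sV_k'e_I)_i+n_ie_{I\setminus i}\,\sC_i(\chi^In_*),\qquad
(\sV_k'e_I)_i:=\sC_i\bigl(\chi^I(n_*e_I+n_ie_{(I\setminus i)*})\bigr).
\]
The operator $\sV_k'$ is bounded on $L^p(\gamma_k)$ and on $L^2(\gamma_k)$.
This follows from Jensen's inequality and $K\in L^1$, since each correlation
in it is independent of $z_*$ or of $z_i$. Define $\rho_k$ by
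\[
F_i=\sC_i(\chi^Ie_{I*})+(\sV_k'e_I)_i+(\rho_k)_i.
\]
We claim that $\|\rho_1\|_p\lesssim1/N$ and that, for $k\geqslant2$,
\begin{equation}\label{eq:rho}
\|\rho_k\|_p\lesssim\frac1N\Bigl(\|\cK e_{k+1}\|_p+\|\cK e_k\|_p+\|e_k\|_p
+\log N\,\|e_{k-1}\|_p+\|e_{k-2}\|_p\Bigr)+\frac1{N^2}.
\end{equation}
To see this, consider a term of \eqref{eq:FP}. Bound $\gamma_I$ by
$\gamma_{I\setminus O}\otimes\gamma_1^{\otimes O}$, and take the norm in
$(z_j)_{j\in O}$ inside the integral by Minkowski's inequality. Since
$W\in L^p$, this gives a factor $O(N^{-|O|})$. Then expand
$e^{P*}_{(I\setminus O)*}$ into correlations $e_l$. One that contains both $i$
and $*$ contributes $O(\|\cK e_l\|_p)$. Any other contributes $O(\|e_l\|_p)$,
as for $\sV_k'$. The terms with a single factor $1/N$ are among those listed
in \eqref{eq:rho}, and the others are $O(N^{-2})$ by \eqref{eq:crude}. It
remains to bound $n_ie_{I\setminus i}\,\sC_i((\chi^I-1)n_*)$. The last factor
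is $O((\log N)/N)$. For $k=1$ it is $O(1/N)$, because $K(e^{-W/N}-1)$ is odd
and $n$ is Lipschitz. The claim follows.

\proofstep{Step 3: Energy inequalities}
Put
\[
b_k=\tn{e_k}_p+N^{-1.11},\qquad k\geqslant1.
\]
The first two terms on the right of \eqref{eq:hier} equal
$\cL_Ie_I-N^{-1}\sum_{i<j}K(x_{ij})\cdot\nabla_{ij}Y_{ij}$, where
\[
Y_{ij}=n_ie_{I\setminus i}+n_je_{I\setminus j}+n_in_je_{I\setminus\{i,j\}}.
\]
We split this source at $|x_{ij}|=r\in[N^{-2},1]$. For $|x_{ij}|>r$, write
\[
K\cdot\nabla_{ij}Y_{ij}=K\cdot v_{ij}Y_{ij}-(\nabla_i^*-\nabla_j^*)(KY_{ij}).
\]
Each correlation in $Y_{ij}$ is independent of $z_i$ or of $z_j$. Integrating
in that variable first, we get
\[
\|\1_{|x_{ij}|>r}KY_{ij}\|_p\lesssim r^{3/p-2}(\|e_{k-1}\|_p+\|e_{k-2}\|_p).
\]
For $|x_{ij}|\leqslant r$, we keep the derivative on $Y_{ij}$. By
\eqref{eq:crude}, $|\nabla_{ij}Y_{ij}|$ is at most a sum of two functions that
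are bounded in $L^2$, one independent of $z_i$ and one independent of $z_j$.
Apply H\"older's inequality in the free variable, with a large exponent on
$e_k$, and then Cauchy--Schwarz in the others. This gives
\[
\iint\1_{|x_{ij}|\leqslant r}|K(x_{ij})||\nabla_{ij}Y_{ij}||e_k|^{p-1}\prec r.
\]
Theorem~\ref{thm:morawetz} now yields
\begin{multline*}
b_k\prec\|e_k(0)\|_{L^p(\gamma_k)}+\|\cK e_{k+1}\|_p+\|\rho_k\|_p\\
+\frac{r^{3/p-2}}N\bigl(\|e_{k-1}\|_p+\|e_{k-2}\|_p\bigr)
+\Bigl(\frac rN\Bigr)^{1/p}+N^{-1.11},
\end{multline*}
with $e_{-1}=0$. In particular $b_k\prec1$. By Corollary~\ref{cor:trace}(i),
\begin{equation}\label{eq:Kb}
\|\cK e_{k+1}\|_p\prec b_{k+1}.
\end{equation}
So the terms of \eqref{eq:rho} that involve $e_k$ can be absorbed on the left.
Choosing $r=N^{-1/2}$, and then $r=N^{-5/4}$, we obtain
\begin{align}
b_k&\prec\|\cK e_{k+1}\|_p+N^{-0.74},&&k\geqslant1,\label{eq:b1}\\
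b_k&\prec\|\cK e_{k+1}\|_p+N^{-0.365}(b_{k-1}+b_{k-2})+N^{-1.11},
&&k\geqslant3.\label{eq:b2}
\end{align}

\proofstep{Step 4: A gain at high order}
Let $\beta_k=\max(b_{k-2},\dots,b_{k+1})$. We show that there are $\kappa>0$
and $k_0\geqslant3$ such that
\begin{equation}\label{eq:gain}
\|e_k\|_p\prec N^{-\kappa}\beta_k\qquad\text{for every fixed }k\geqslant k_0.
\end{equation}
Write $\|\cdot\|_p'$ for the norm with $\gamma_1^{\otimes k}$ in place of
$\gamma_k$. The two norms are comparable on
$\mathcal G=\{\min_{i\ne j}|x_{ij}|\geqslant N^{-4/5}\}$. The free semigroup
$\sP_s=e^{s\cL_k^0}$ is a contraction on each $L^q(\gamma_1^{\otimes k})$. For
$s\leqslant1$ and $p'=p/(p-1)$, its explicit Gaussian kernel gives
$|\nabla_v\sP_s^*f|\lesssim s^{-1/2}(\sP_s^*|f|^{p'})^{1/p'}$. By duality,
$\sP_s\nabla_v^*$ has norm $O(s^{-1/2})$ on $L^p(\gamma_1^{\otimes k})$.

Consider the correlation without Gibbs weights,
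\[
\tilde e=\sum_{A\subset I}(-n)^{I\setminus A}e^{-U_A}h_A.
\]
It is bounded in every $L^q(\gamma_1^{\otimes k})$. Let $\delta\leqslant1$,
and let $\varphi_i(z')$ be the transition density of a free Langevin particle
from $z'$ to $z_i$ in time $\delta$. Then
$\|\varphi_i\|_{W^{1,\infty}}\lesssim\delta^{-C_2}$ for an absolute constant
$C_2\geqslant1$, and
\[
\sP_\delta\tilde e(t)(z_1,\dots,z_k)\prod_iM(v_i)
=\Expect\Bigl[\omega_t\prod_{i\in[k]}
\bigl(\varphi_i(Z^i_t)-\langle\varphi_i,m_t\rangle\bigr)\Bigr].
\]
By exchangeability, we may average the product over all $k$-tuples of distinct
particles. Inclusion--exclusion writes this average as a sum over the
partitions of $[k]$. A singleton $\{i\}$ gives the factor
$\langle\varphi_i,\mu_t-m_t\rangle$. A block of size $l\geqslant2$ gives a
factor $O(\delta^{-C_2l}N^{1-l})$. By Proposition~\ref{prop:apriori}(ii), the
expectation is $O(\delta^{-C_2k}N^{-k/800})$.

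Choose $\delta=N^{-1/(1600C_2)}$ and $k_0=12\cdot1600$. Then
$|\sP_\delta\tilde e|\lesssim N^{-2}$ wherever
$\prod_iM(v_i)\geqslant N^{-10}$. The remaining set has measure $O(N^{-5})$,
so H\"older's inequality gives
\begin{equation}\label{eq:weak}
\|\sP_\delta\tilde e\|_p'\lesssim N^{-2}.
\end{equation}

Next we compare $\tilde e$ with $e_k$. The complement of $\mathcal G$ has
measure $O(N^{-12/5})$, so
$\|\1_{\mathcal G^c}\tilde e\|'_p\prec N^{-1.19}$. Expanding the exponentials,
\[
\tilde e-e_k=-\frac1N\sum_{i<j}W(x_{ij})e_I^{\{i,j\}}
+O\Bigl(U_k^2\sum_{A\subset I}h_A\Bigr).
\]
On $\mathcal G$, the first term has norm $O(N^{-1/5}\beta_k)$. The second has
norm $\prec N^{-2}N^{\frac45(2-3/p)}\leqslant N^{-3/2}$. Since
$\beta_k\geqslant N^{-1.11}$,
\begin{equation}\label{eq:compare}
\|\tilde e-\1_{\mathcal G}e_k\|_p'\prec N^{-0.08}\beta_k.
\end{equation}

Finally, let $r=\delta^{1/4}$ and $u=e_k\prod_{i<j}\zeta(|x_{ij}|/r)$. This
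function is supported in $\mathcal G$. By Corollary~\ref{cor:trace}(i),
\begin{equation}\label{eq:diag}
\|e_k-u\|_p\prec r^{1/(2p)}\beta_k.
\end{equation}
On the support of the cutoff, $|K|/N$ is bounded, and the gradient of the
cutoff is $O(1/r)$. By \eqref{eq:hier}, \eqref{eq:rho} and \eqref{eq:Kb}, we
therefore have $\partial_tu=\cL^0_ku+\nabla_v^*J+S$ on all of $\X^k$, with
$\|J\|_p'+\|S\|_p'\prec\beta_k/r$. For $t\geqslant\delta$, apply Duhamel's
formula on $[t-\delta,t]$ and Young's convolution inequality in time. For
$t\leqslant\delta$, use the supremum in time contained in $b_k$. This gives
\[
\|u\|_p'\prec\|\sP_\delta u\|_p'+\bigl(\delta^{1/2}/r+\delta^{1/p}\bigr)\beta_k.
\]
By \eqref{eq:weak}, \eqref{eq:compare} and \eqref{eq:diag},
$\|\sP_\delta u\|_p'\prec(N^{-0.08}+r^{1/(2p)})\beta_k$. A second use of
\eqref{eq:diag} proves \eqref{eq:gain}, with $\kappa$ independent of $k$.

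\proofstep{Step 5: Solving the inequalities}
Let $k\geqslant k_0$. Split $\cK$ at the distance $r=N^{-\kappa/3}$. By
Corollary~\ref{cor:trace}(i) and \eqref{eq:gain},
\[
\|\cK e_{k+1}\|_p\prec r^{1-2/p}b_{k+1}+r^{-2}\|e_{k+1}\|_p
\prec N^{-\kappa'}\beta_{k+1},
\]
where $\kappa'\in(0,0.365)$ does not depend on $k$. So \eqref{eq:b2} becomes
\[
b_k\prec N^{-\kappa'}\max_{|l-k|\leqslant2}b_l+N^{-1.11},\qquad
k\geqslant k_0.
\]
Start from $b_l\prec1$ and iterate this $\lceil2/\kappa'\rceil$ times. We find
that $b_k\prec N^{-1.11}$ for every fixed
$k\geqslant k_0+2\lceil2/\kappa'\rceil$.

We now descend through the finitely many lower levels, using \eqref{eq:Kb}. By
\eqref{eq:b1}, $b_k\prec N^{-0.74}$ for all $k\geqslant1$. Then \eqref{eq:b2}
gives $b_k\prec b_{k+1}+N^{-1.105}$ for $k\geqslant3$. A second descent yields
\[
b_k+\|\cK e_k\|_p\prec N^{-1.105},\qquad k\geqslant3,
\]
which contains the first claim of the proposition.

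It remains to read \eqref{eq:e1} and \eqref{eq:e2} off \eqref{eq:hier}. For
$k=1$, take $J_1=\rho_1+(\sV_1'-\sV_1)e_1$. The operator $\sV_1'-\sV_1$ has
norm $O((\log N)/N)$, so $\|J_1\|_2\lesssim1/N$. Theorem~\ref{thm:morawetz}
with exponent $2$, applied to \eqref{eq:e1}, then gives
$\|e_1\|_2+\|\nabla_ve_1\|_2\prec N^{-0.74}$. For $k=2$, take
\[
\sV_2=\sV_2',\qquad (J_2)_i=\sC_i(\chi^{[2]}e_3)+(\rho_2)_i,\qquad
Y'=\nabla_{12}(Y_{12}-n_1n_2).
\]
Then $\|J_2\|_2\lesssim1/N$ by \eqref{eq:rho} and the bounds just proved. The
bound on $Y'$ holds with $y=C(|e_0-1|+|e_1|+|\nabla_ve_1|)$.\qed

\begin{thebibliography}{99}\small

\bibitem{BPS} A.~V. Bobylev, M.~Pulvirenti and C.~Saffirio. From particle
systems to the Landau equation: a consistency result. \emph{Comm. Math. Phys.}
319, 2013.

\bibitem{BLB} T.~Bodineau and P.~Le Bris. Linear Landau equation as a limit of
a tagged particle in mean field interaction with a free gas. arXiv:2602.16440.

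\bibitem{Bouchut} F.~Bouchut. Existence and uniqueness of a global smooth
solution for the Vlasov--Poisson--Fokker--Planck system in three dimensions.
\emph{J. Funct. Anal.} 111, 1993.

\bibitem{BJS} D.~Bresch, P.-E. Jabin and J.~Soler. A new approach to the
mean-field limit of Vlasov--Fokker--Planck equations. arXiv:2203.15747.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao.
Global existence and scattering for rough solutions of a nonlinear
Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} 57, 2004.

\bibitem{Duerinckx} M.~Duerinckx. On the size of chaos via Glauber calculus in
the classical mean-field dynamics. \emph{Comm. Math. Phys.} 382, 2021.

\bibitem{DJ} M.~Duerinckx and P.-E. Jabin. Correlation estimates for Brownian
particles with singular interactions. arXiv:2510.01507.

\bibitem{DSR} M.~Duerinckx and L.~Saint-Raymond. Lenard--Balescu correction to
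mean-field theory. \emph{Probab. Math. Phys.} 2, 2021.

\bibitem{FengWang} X.~Feng and Z.~Wang. Modulated Gibbs measure and mean-field
limit for 3D Vlasov--Poisson--Fokker--Planck equations. arXiv:2609.08640.

\bibitem{HCR} E.~Hess-Childs and K.~Rowan. Higher-order propagation of chaos
in $L^2$ for interacting diffusions. \emph{Probab. Math. Phys.} 6, 2025.

\bibitem{JiangWu1} N.~Jiang and J.~Wu. Quantitative propagation of chaos in
total variation for unregularized Vlasov--Riesz--Fokker--Planck systems.
arXiv:2609.23709.

\bibitem{JiangWu2} N.~Jiang and J.~Wu. Quantitative propagation of chaos for
the repulsive Vlasov--Riesz--Fokker--Planck equation with rough initial data.
arXiv:2610.40422.

\bibitem{LackerGibbs} D.~Lacker. Quantitative approximate independence for
continuous mean field Gibbs measures. \emph{Electron. J. Probab.} 27, 2022.

\bibitem{LackerHier} D.~Lacker. Hierarchies, entropy, and quantitative
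propagation of chaos for mean field diffusions. \emph{Probab. Math. Phys.} 4,
2023.

\bibitem{LLF} D.~Lacker and L.~Le Flem. Sharp uniform-in-time propagation of
chaos. \emph{Probab. Theory Related Fields} 187, 2023.

\bibitem{Landau} L.~D. Landau. Die kinetische Gleichung f\"ur den Fall
Coulombscher Wechselwirkung. \emph{Phys. Z. Sowjetunion} 10, 1936.

\bibitem{LP} P.-L. Lions and B.~Perthame. Lemmes de moments, de moyenne et de
dispersion. \emph{C. R. Acad. Sci. Paris S\'er. I} 314, 1992.

\bibitem{Morawetz} C.~S. Morawetz. Time decay for the nonlinear Klein--Gordon
equation. \emph{Proc. Roy. Soc. London Ser. A} 306, 1968.

\bibitem{Oelschlager} K.~Oelschl\"ager. A fluctuation theorem for moderately
interacting diffusion processes. \emph{Probab. Theory Related Fields} 74,
1987.

\bibitem{PPS} T.~Paul, M.~Pulvirenti and S.~Simonella. On the size of chaos in
the mean field dynamics. \emph{Arch. Ration. Mech. Anal.} 231, 2019.

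\bibitem{RenWang} Z.~Ren and S.~Wang. Size of chaos for Gibbs measures of mean
field interacting diffusions. arXiv preprint, November 2024.

\bibitem{VW} J.~J.~L. Vel\'azquez and R.~Winter. The two-particle correlation
function for systems with long-range interactions. arXiv:1803.01163.

\bibitem{SWang} S.~Wang. Sharp local propagation of chaos for mean field
particles with $W^{-1,\infty}$ kernels. arXiv preprint, 2024.

\end{thebibliography}
\end{document}
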